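\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Eigenvalue Multiplicities in Sparse Random Graphs:\\ Exact Atomic Masses and Gaussian Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Erd\H{o}s--R\'enyi graph $G(n,c/n)$ has a dense set of eigenvalues whose multiplicities are proportional to $n$. For the eigenvalue zero, the limiting proportion is given by the Karp--Sipser formula and the fluctuations are known to be Gaussian. However, the proofs use structure that is special to the kernel. This paper treats every eigenvalue $\lambda$ and every mean degree $c>0$. We show that the limiting proportion is determined by one scalar equation, built from the trees that have a nowhere-zero $\lambda$-eigenvector, and that eigenvectors with bounded support account for all of it. We also show that the multiplicities of any finitely many such eigenvalues are jointly asymptotically Normal, with variances of order $n$. The main difficulty is that a single vertex can affect a multiplicity through arbitrarily distant parts of the graph. We therefore study a perturbed eigenspace, whose dimension differs from the multiplicity by $o(\sqrt n)$, and prove that the influence of a vertex on this dimension is approximately local.
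\end{abstract}

\section{Introduction}

We study how many times a given number occurs as an eigenvalue of a sparse random graph. Let $G_n$ be the Erd\H{o}s--R\'enyi graph on $n$ vertices with edge probability $c/n$, and let $M_n(\lambda)$ be the multiplicity of $\lambda$ in its adjacency spectrum. The empirical distribution of the eigenvalues converges to a deterministic measure $\mu_c$ \citep{ksv,bl}. Unlike the semicircle law, this measure has a dense set of atoms \citep{ccfst}, one at each totally real algebraic integer \citep{salez15}. Three questions arise for each atom: how large it is, which eigenvectors produce it, and how $M_n(\lambda)$ fluctuates.

These questions are well understood for $\lambda=0$. \citet{bls} showed that the mass at zero is given by the formula of \citet{ks}, \citet{gkss23} described the kernel combinatorially, and \citet{gkss24} proved a central limit theorem for its dimension. These works use two special facts: deleting a leaf together with its neighbor preserves the dimension of the kernel, and the resolvent of a tree obeys a monotone recursion on the imaginary axis. Neither has a direct analog when $\lambda\neq0$. To our knowledge, the three questions have remained open at every non-zero atom when $c>1$, which is when the graph has a giant component.

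We answer them for all $\lambda$ and all $c$. We give a formula for $\mu_c(\{\lambda\})$ that contains the Karp--Sipser formula as a special case. We show that eigenvectors supported in bounded neighborhoods span all but a vanishing fraction of each eigenspace. Finally, we prove a joint central limit theorem for multiplicities. The proofs replace the eigenspace by a slightly perturbed one, for which the effect of deleting a vertex obeys a recursion on a tree. This recursion can have several stationary solutions. We identify the correct one by showing that any other would force $G_n$ to contain small subgraphs with too many edges.

Section \ref{s:setup} introduces notation and the generating function that appears in our results. Section \ref{s:results} states the three limit theorems. Section \ref{s:influence} describes the perturbation and the approximation on which they rest, Section \ref{s:examples} works out examples, and Section \ref{s:discussion} discusses what remains open. All proofs are in the Supplementary Material.

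\subsection{Related Work}

The closest work on non-zero atoms is \citet{salez20}. For any unimodular random tree, he showed that the support of an eigenspace splits into finite blocks, and he expressed the mass of the atom through the geometry of these blocks. Our formula has the same form, namely blocks minus boundary vertices. His expression involves the law of the support, which it leaves undetermined; we determine that law for the Erd\H{o}s--R\'enyi graph. \citet{golinelli} estimated atomic masses for large uniform trees by enumeration and simulation. For percolation on amenable lattices, all atoms come from finitely supported eigenvectors \citep{veselic}. This can fail without amenability. For example, the $(2,3)$-biregular tree has an atom at zero and no finitely supported eigenvector.

Central limit theorems for $\sum_i f(\lambda_i)$, where the $\lambda_i$ are the eigenvalues of $G_n$, are known for sufficiently regular $f$ \citep{st,bgm}. They have been extended to inhomogeneous graphs \citep{zz} and geometric graphs \citep{hno}. A multiplicity corresponds to the indicator of a single point, which these results do not cover. When $c<1$, fluctuations can be studied by counting tree components \citep{pittel}. For general $c$, the closest result is the rank theorem of \citet{gkss24}, which is the case $\lambda=0$ of our Theorem \ref{thm:clt}. Their proof follows the leaf-removal process, and for $c>e$ it relies on \citet{gkss23}. Ours uses neither, and handles all $c$ in one argument.

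Several of our tools come from elsewhere. Adding a few random constraints to remove short linear relations is the pinning method of \citet{ceghr}, which \citet{hmz} applied to both rows and columns of symmetric matrices. The need to exclude an unstable fixed point also arises in \citet{cckl}. Our count of branch points is modeled on the trifurcation argument of \citet{bk}. Deducing Normality from approximately local increments goes back at least to \citet{kl}; see \citet{cao} for sparse random graphs.

\section{Setup and Spectral Atoms} \label{s:setup}

\subsection{Notation}

The graph $G_n$ has vertex set $\{1,\dots,n\}$ and adjacency matrix $A_n$, so that $M_n(\lambda)=\dim\ker(A_n-\lambda I)$. The mean degree $c>0$ is fixed. For a subspace $K\subseteq\R^n$, we let $\supp K$ be the set of coordinates at which some vector of $K$ is non-zero. We write $\I(\cdot)$ for an indicator, and ``with high probability'' means with probability tending to one.

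The \emph{depth-$R$ neighborhood} of a vertex $v$ consists of $v$ and all edges with an endpoint at distance less than $R$ from $v$. Its vertices at distance $R$ form its \emph{boundary}, and the others form its \emph{interior}.

\subsection{Atoms of the Limiting Spectrum}

We recall two known facts. First, $M_n(\lambda)/n\to\mu_c(\{\lambda\})$ in probability for every real $\lambda$ (\citealt{atv}; see also \citealt{salez20}). We use this only to interpret the limit that we compute. Second, a real number is an eigenvalue of some finite tree if and only if it is a totally real algebraic integer, meaning a root of a monic integer polynomial whose roots are all real \citep{salez15}. For all other $\lambda$, the multiplicity $M_n(\lambda)$ is identically zero.

\subsection{Blocks and Their Generating Function}

Fix $\lambda$. We call a finite tree a \emph{block} if it has a $\lambda$-eigenvector with no zero entry. Each connected component of the support of an eigenvector of a tree is a block, so blocks exist exactly when $\lambda$ is a totally real algebraic integer. Let $a_k$ be the number of blocks with vertex set $\{1,\dots,k\}$, and define
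\begin{align}
  \Theta(s)=\sum_{k\ge1}\frac{a_k}{k!}s^k, \qquad F(s)=s\Theta'(s)=\sum_{k\ge1}\frac{a_k}{(k-1)!}s^k . \label{eqn:gf}
\end{align}
These series depend on $\lambda$ but not on $c$, and they may be infinite for large $s$. Our results involve the equation
\begin{align}
  u=c\exp\{-F(ce^{-u})\}, \qquad 0<u\le c. \label{eqn:fixed}
\end{align}
Let $u_*$ be its largest solution, whose existence is part of Theorem \ref{thm:mass}, and set
\begin{align*}
  s_*=ce^{-u_*}, \qquad x_*=F(s_*)/c .
\end{align*}

\section{Limit Theorems for Eigenvalue Multiplicities} \label{s:results}

\subsection{The Mass of an Atom}

Our first result computes the mass of every atom.

\begin{theorem} \label{thm:mass}
For every $c>0$ and $\lambda\in\R$, equation \eqref{eqn:fixed} has a largest solution, and $F(s_*)\le1$. Furthermore, $M_n(\lambda)/n$ converges in probability to
\begin{align}
  m_c(\lambda)=\frac{\Theta(s_*)}{c}-\Big[1-e^{-F(s_*)}\{1+F(s_*)\}\Big]. \label{eqn:mass}
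\end{align}
In particular, $\mu_c(\{\lambda\})=m_c(\lambda)$.
\end{theorem}

The two terms in \eqref{eqn:mass} can be read as unknowns minus equations. The first is the number of blocks per vertex in the support of the eigenspace, and each block carries one free amplitude. The second is the probability that a Poisson variable with mean $F(s_*)$ is at least two. It counts the vertices that border this support, each of which imposes one equation.

The next result identifies the eigenvectors. Let $M_n^R(\lambda)$ be the dimension of the span of those $\lambda$-eigenvectors that are supported within distance $R$ of some vertex. Let $S_n^R$ be the set of vertices $v$ such that some $\lambda$-eigenvector is non-zero at $v$ and supported within distance $R$ of $v$.

\begin{theorem} \label{thm:local}
For every $c>0$ and $\lambda\in\R$, the following hold.
\begin{enumerate}
  \item[(i)] $\lim_{R\to\infty}\limsup_{n\to\infty}n^{-1}\E\{M_n(\lambda)-M_n^R(\lambda)\}=0$.
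  \item[(ii)] Let $k_n\to\infty$ with $k_n=o(n)$, and let $S_n$ be the support of the space of $\lambda$-eigenvectors that vanish on $\{1,\dots,k_n\}$. Then $|S_n|/n\to x_*$ in probability, and
  \begin{align*}
    \lim_{R\to\infty}\limsup_{n\to\infty}n^{-1}\E|S_n\setminus S_n^R|=0 .
  \end{align*}
\end{enumerate}
\end{theorem}

Part (i) leaves room for $o(n)$ further eigenvectors. Part (ii) limits how far they can spread: after we impose a number of conditions that grows arbitrarily slowly, the eigenspace is essentially confined to the vertices reached by local eigenvectors.

\subsection{The Fluctuations of an Atom}

An error of $o(n)$ is too large to say anything about fluctuations, so the next result does not follow from Theorem \ref{thm:local}(i).

\begin{theorem} \label{thm:clt}
Let $c>0$ and $\lambda_1,\dots,\lambda_d\in\R$. The limits $\Sigma_{ij}=\lim_n n^{-1}\Cov\{M_n(\lambda_i),M_n(\lambda_j)\}$ exist, and
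\begin{align*}
  \left(\frac{M_n(\lambda_j)-\E M_n(\lambda_j)}{\sqrt n}\right)_{j=1}^d\rightarrow N(0,\Sigma)
\end{align*}
in distribution. Furthermore, $\Sigma_{jj}>0$ if and only if $\lambda_j$ is a totally real algebraic integer.
\end{theorem}

Thus, every multiplicity is either identically zero or asymptotically Normal with variance of order $n$. No value of $c$ is excluded.

\section{Approximating the Influence of a Vertex} \label{s:influence}

All three theorems come from understanding how the multiplicity changes when one vertex is deleted. A single eigenvector with large support could alter this change for most vertices at once. We remove that sensitivity with a small random perturbation.

\subsection{A Perturbed Eigenspace}

Write $H=A_n-\lambda I$, and let $\theta,\theta'$ depend on $n$ in such a way that
\begin{align}
  \theta\to0,\qquad \theta'/\theta\to0,\qquad n\theta'\to\infty. \label{eqn:rates}
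\end{align}
Draw $\alpha\sim\text{Unif}(0,\theta)$ and $\beta\sim\text{Unif}(0,\theta')$. Given these, place each vertex in a set $U$ with probability $\alpha$ and in a set $V$ with probability $\beta$. All choices are independent of each other and of the graph. We call the vertices of $U\cup V$ \emph{marked}, and subgraphs inherit their marks. Define
\begin{align*}
  K=K(G_n)=\{\psi\in\R^n:\ \psi_v=0\text{ for }v\in U,\ \ (H\psi)_v=0\text{ for }v\notin V\}.
\end{align*}
This is the kernel of $H$ after the columns in $U$ and the rows in $V$ are deleted. Hence
\begin{align}
  |\dim K-M_n(\lambda)|\le|U|+|V|, \label{eqn:close}
\end{align}
and the \emph{influence} $\Delta_v=\dim K(G_n)-\dim K(G_n-v)$ lies in $\{-1,0,1\}$.

We call $\psi_v$ the \emph{value} and $(H\psi)_v$ the \emph{source} of $\psi$ at $v$. For a set $P$ of unmarked vertices, the attainable values and sources form the subspace
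\begin{align*}
  L_P=\Big\{\big(\psi_v,(H\psi)_v\big)_{v\in P}:\ \psi_w=0\text{ for }w\in U,\ \ (H\psi)_w=0\text{ for }w\notin V\cup P\Big\}.
\end{align*}
Each proper subspace of $\R^2$ is exactly one of
\begin{align*}
  L(g)=\{(g\sigma,\sigma):\sigma\in\R\}\ \text{ for }g\in\R,\qquad L(\infty)=\R\times\{0\},\qquad L(*)=\{(0,0)\}.
\end{align*}
The \emph{state} of $v$ is the $g_v\in\R\cup\{\infty,*\}$ with $L_{\{v\}}=L(g_v)$. If $v$ is marked or $L_{\{v\}}=\R^2$, we set $g_v=*$. Among the vectors that define $L_{\{v\}}$, those with zero source form $K(G_n)$, and those with zero value form $K(G_n-v)$. Thus, for unmarked $v$,
\begin{align}
  \Delta_v=\I(g_v=\infty)-\I(g_v=0). \label{eqn:influence}
\end{align}

\subsection{A Local Approximation}

Consider the root of a tree whose children have states $g_1,\dots,g_k$ in their own subtrees. If the root has value $t$, then each child must have source $-t$ in its subtree. The subspace at the root is therefore
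\begin{align}
  \Big\{\Big(t,\,-\lambda t+\sum_i\psi_i\Big):\ (\psi_i,-t)\in L(g_i)\text{ for all }i\Big\}. \label{eqn:subspace}
\end{align}
This equals $L(g)$, where
\begin{align}
  g=\begin{cases}
    0 & \text{if some } g_i=\infty,\\
    * & \text{if no } g_i=\infty \text{ and some } g_i=*,\\
    -1/(\lambda+\sum_i g_i) & \text{otherwise, with } -1/0=\infty.
  \end{cases} \label{eqn:recursion}
\end{align}

Suppose that the depth-$R$ neighborhood of $v$ is a tree. Give its boundary the state $*$ and apply \eqref{eqn:recursion}. Set $\Delta_v^R=1$ if $v$ receives the state $\infty$, and $\Delta_v^R=-1$ if it receives the state $0$. In every other case, including when the neighborhood is not a tree, set $\Delta_v^R=0$. This variable does not depend on the marks. When $\Delta^R_v=1$, extending the solution on the tree by zero gives an eigenvector of $G_n$ that is non-zero at $v$, so $v\in S_n^R$.

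\begin{proposition} \label{prop:influence}
Let the edge probability $p$ satisfy $np\to c>0$, and assume \eqref{eqn:rates}. Then \eqref{eqn:fixed} has a largest solution, $|\supp K|/n\to x_*$ in probability, and
\begin{align*}
  \PP(\Delta_1=1)\to x_*,\qquad \PP(\Delta_1=-1)\to1-e^{-cx_*},\qquad \lim_{R\to\infty}\limsup_{n\to\infty}\PP(\Delta_1\ne\Delta_1^R)=0 .
\end{align*}
\end{proposition}

The proof has three parts. The perturbation makes the states approximately stationary under \eqref{eqn:recursion}. Next, setting one coordinate of an eigenvector to zero forces others to vanish, and these implications spread like a branching process. That process cannot be supercritical, because small subgraphs of $G_n$ have few cycles. Finally, an identity for $F$ shows that only one stationary solution meets this requirement.

\section{Examples} \label{s:examples}

When $\lambda=0$, the only block is a single vertex, because a kernel vector vanishes at the neighbor of any leaf. Thus $\Theta(s)=F(s)=s$, and \eqref{eqn:mass} becomes
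\begin{align*}
  m_c(0)=\frac{s_*+u_*+s_*u_*}{c}-1,\qquad u_*=ce^{-s_*},\quad s_*=ce^{-u_*}.
\end{align*}
This is the Karp--Sipser formula.

When $\lambda=\pm1$, the smallest block is an edge. The next is the tree on six vertices formed by two adjacent vertices with two leaves each. Hence $\Theta(s)=s^2/2+s^6/8+\cdots$, and expanding \eqref{eqn:mass} as $c\to0$ gives
\begin{align*}
  m_c(\pm1)=\frac c2e^{-2c}+\frac{c^4}{2}+O(c^5).
\end{align*}
This agrees with a direct count of components. The first term comes from isolated edges. The second comes from paths on five vertices, whose eigenvector $(1,1,0,-1,-1)$ consists of two blocks and one boundary vertex.

For any atom $\lambda$, let $k$ be the smallest size of a block. Since $u_*\ge c/e$, we have $cF(s_*)\to0$ and $s_*\sim ce^{-c}$ as $c\to\infty$. Therefore $m_c(\lambda)\sim(a_k/k!)\,c^{k-1}e^{-kc}$. For large $c$, almost all of the atom thus comes from components that are smallest blocks, even though almost all vertices lie in the giant component.

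\section{Discussion and Conclusion} \label{s:discussion}

The Karp--Sipser formula and the central limit theorem for the rank are the simplest cases of results that hold at every atom of the Erd\H{o}s--R\'enyi spectrum. The eigenvalue enters the mass only through the generating function of its blocks.

Some questions remain. First, Theorem \ref{thm:clt} centers the multiplicity at its expectation, as do \citet{gkss24}. We have not shown that $\E M_n(\lambda)-nm_c(\lambda)=o(\sqrt n)$, and we obtain $\Sigma$ as a limit without a closed form.

Second, Theorem \ref{thm:local} does not exclude a bounded number of eigenvectors with large support. Excluding them would be a step toward an exact combinatorial formula for $M_n(\lambda)$, like that of \citet{gkss23} for the kernel.

Finally, the identity that singles out $u_*$ uses the Poisson degree distribution. For other degree sequences, the correct solution need not be the one generated by local eigenvectors, as is already known at zero \citep{bls}.

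\newpage
\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\begin{description}
\item Section \ref{as:decouple}: Decoupling of vertices and the reduction to a tree.
\item Section \ref{as:branch}: A bound on the number of branch points.
\item Section \ref{as:gf}: Properties of the equation \eqref{eqn:fixed}.
\item Section \ref{as:prop}: Proof of Proposition \ref{prop:influence}.
\item Sections \ref{as:mass}--\ref{as:clt}: Proofs of Theorems \ref{thm:mass}, \ref{thm:local} and \ref{thm:clt}.
\end{description}

\noindent
Sections \ref{as:decouple}--\ref{as:prop} assume $np\to c$ and \eqref{eqn:rates}. These assumptions continue to hold when a fixed number of vertices is deleted.

\section{How the Perturbation Decouples Vertices} \label{as:decouple}

We call a set $P$ \emph{decoupled} if its vertices are unmarked and $L_P=\prod_{v\in P}L(g_v)$.

\begin{lemma} \label{lem:decouple}
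For fixed $\ell$, the set $\{1,\dots,\ell\}$ is decoupled with high probability.
\end{lemma}

\begin{proof}
Let $K^*=\{\varphi:\varphi_v=0\text{ for }v\in V,\ (H\varphi)_v=0\text{ for }v\notin U\}$. Because $H$ is symmetric, the system
\begin{align}
  \psi_v=0\ \ (v\in U),\qquad (H\psi)_v=\sigma_v\ \ (v\notin V) \label{eqn:system}
\end{align}
is solvable if and only if $\sigma$ is orthogonal to $K^*$.

For any set function $f$ and fixed $\alpha$, we have $\frac{d}{d\alpha}\E f(U)=(1-\alpha)^{-1}\sum_y\E\{f(U\cup\{y\})-f(U)\}$. Suppose that $f$ is monotone, with values in an interval of length $b$. Integrating over $\alpha$ shows that, for an independent uniform vertex $y$,
\begin{align}
  \E|f(U\cup\{y\})-f(U)|\le\frac{b}{n\theta}. \label{eqn:monotone}
\end{align}
The same holds for $V$, with $\theta'$ in place of $\theta$. We apply these bounds conditionally on all the other randomness.

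By exchangeability, we may take $P=\{y_1,\dots,y_\ell\}$ with the $y_i$ independent and uniform. They are distinct and unmarked with high probability. The following four properties also hold with high probability.
\begin{enumerate}
\item \emph{The restriction of $K$ to $P\cap\supp K$ is surjective.} Let $f$ be the rank of the coordinates $y_1,\dots,y_j$ as linear functionals on $K$. It is non-increasing in $U$. Adding $y$ to $U$ lowers it exactly when the coordinate $y$ is non-zero on $K$ and lies in the span of these functionals. By \eqref{eqn:monotone}, this happens for $y=y_{j+1}$ with probability at most $j/(n\theta)$. Now sum over $j<\ell$.

\item \emph{The restriction of $K^*$ to $P\cap\supp K^*$ is surjective.} The argument is the same, using $V$.

\item For $v\in P\setminus\supp K^*$, let $\psi^v$ solve \eqref{eqn:system} when $\sigma$ is the unit vector at $v$. \emph{Then $\psi^v_y=0$ for all $y\in P\setminus\supp K$ with $y\ne v$.} Indeed, $\psi^v_y$ does not depend on the choice of solution, because $y\notin\supp K$. If it is non-zero, adding $y$ to $U$ makes the system unsolvable, and so puts $v$ in $\supp K^*$. Apply \eqref{eqn:monotone} to $f=\I(v\in\supp K^*)$, which is non-decreasing in $U$.

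\item \emph{We have $P\cap\supp K\subseteq\supp K^*$.} Let $K_0$ consist of the vectors in $\ker H$ that vanish on $U\cup V$. Then $K_0\subseteq K\cap K^*$, and $f=\dim K-\dim K_0$ lies in $[0,2|V|]$. Adding $y$ to $U$ lowers $f$ by $\I(y\in\supp K\setminus\supp K_0)$. By \eqref{eqn:monotone}, this event has probability at most $2\E|V|/(n\theta)=\theta'/\theta$.
\end{enumerate}

Assume these properties. By property 2, a source $\sigma$ on $P$ is attainable if and only if it vanishes on $\supp K^*$, and the solutions are then $\sum_v\sigma_v\psi^v+K$. By properties 1 and 4, the vertices of $P\cap\supp K$ have zero source and arbitrary values. By property 3, any other $y\in P$ has value $\sigma_y\psi^y_y$ if $y\notin\supp K^*$, and value zero otherwise. Thus $L_P$ is a product of proper subspaces of $\R^2$. The same description applies to each singleton in $P$, so the factors are the $L(g_v)$.
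\end{proof}

Let $\nu_n$ be the empirical distribution of the states in $G_n$. A decoupled vertex lies in $\supp K$ if and only if its state is $\infty$. Thus,
\begin{align}
  |\supp K|/n-\nu_n(\infty)\to0\quad\text{in probability}. \label{eqn:support}
\end{align}

For a distribution $\nu$ on states, define a labeled tree as follows. Take a Galton--Watson tree with Poisson$(c)$ offspring, cut at depth $R$. Give the vertices at depth $R$ independent states from $\nu$, and label the others by \eqref{eqn:recursion}. Let $\PP_{R,\nu}$ be the law of this tree, and let $x_R(\nu)$ be the probability that its root has state $\infty$. In particular, $x_0(\nu)=\nu(\infty)$.

\begin{lemma} \label{lem:tree}
Fix $R$. Let $G'$ be obtained from $G_n$ by deleting the interior of the depth-$R$ neighborhood of vertex $1$. With high probability, this neighborhood is an unmarked tree whose boundary is decoupled in $G'$. On this event, label the boundary by its states in $G'$ and the interior by \eqref{eqn:recursion}. Then:
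\begin{enumerate}
\item[(a)] The root has label $g_1$. Every $\psi\in K(G_n)$ satisfies $(\psi_v,-\psi_{v'})\in L(g)$ whenever $v$ has parent $v'$ and label $g$.
\item[(b)] The law of the labeled tree is within $o(1)$ of $\E\,\PP_{R,\nu_n}$ in total variation.
\item[(c)] $x_R(\nu_n)-\nu_n(\infty)\to0$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat at once the neighborhoods of vertices $1$ and $2$, with any fixed depths $R_1,R_2\ge0$, and delete both interiors. The case of one neighborhood is identical. With high probability the neighborhoods are disjoint unmarked trees, and their shapes converge in total variation to independent Galton--Watson trees. Given the neighborhoods, $G'$ is an Erd\H{o}s--R\'enyi graph on the remaining vertices. By Lemma \ref{lem:decouple}, the union $P$ of the boundaries is decoupled in $G'$ with high probability.

The equation of $G_n$ at a boundary vertex $v$ with parent $v'$ says that the source at $v$ in $G'$ is $-\psi_{v'}$. By decoupling, values on the trees extend to the rest of the graph if and only if $(\psi_v,-\psi_{v'})$ lies in the subspace given by the label of $v$, for each such $v$. The two trees therefore do not interact, and either can be given the zero solution. Applying \eqref{eqn:subspace} from the boundary to the root proves (a) for both roots. This includes a root with $R_i=0$, whose state is then the same in $G_n$ and $G'$.

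The same reasoning applies when we delete only the vertex $n$ and take $P$ to consist of its neighbors and $1,\dots,\ell$. It shows that $1,\dots,\ell$ have the same states in $G_n$ and $G_n-n$ with high probability. By iteration, deleting any fixed number of vertices changes the joint law of $\ell$ states by $o(1)$ in total variation. In $G_n$, this joint law is within $\ell^2/n$ of $\E\nu_n^{\otimes\ell}$, by exchangeability. Hence the pair of labeled trees has law within $o(1)$ of $\E[\PP_{R_1,\nu_n}\otimes\PP_{R_2,\nu_n}]$, which gives (b).

Computing $\PP(g_1=g_2=\infty)$ in two ways now gives
\begin{align*}
  \E\{x_{R_1}(\nu_n)x_{R_2}(\nu_n)\}=\E\{\nu_n(\infty)^2\}+o(1).
\end{align*}
Taking $R_1,R_2\in\{0,R\}$ shows that $\E\{x_R(\nu_n)-x_0(\nu_n)\}^2\to0$, which gives (c).
\end{proof}

\section{Counting Branch Points} \label{as:branch}

We call two vertices of $\supp K$ \emph{parallel} if their coordinates are proportional as functionals on $K$. This is an equivalence relation. Let $Q$ be the subgraph of $G_n$ with the following edges:
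\begin{itemize}
\item each edge that joins two parallel vertices;
\item the edges $bv$ and $bw$, whenever $b\notin\supp K$ has exactly two neighbors $v,w$ in $\supp K$ and these are parallel.
\end{itemize}
A vertex is an \emph{$r$-branch point} if it starts three paths of length $r$ in $Q$ that are otherwise disjoint.

\begin{lemma} \label{lem:branch}
For every $r\ge1$, $\limsup_n\PP(\text{vertex $1$ is an $r$-branch point})\le1/r$.
\end{lemma}

\begin{proof}
Two vertices that form a decoupled set are not parallel. Thus, by Lemma \ref{lem:decouple}, the largest parallel class has size $o_P(n)$. Each non-trivial component of $Q$ lies within one class and its neighbors. The sum of the squared degrees in $G_n$ is $O_P(n)$, so the Cauchy--Schwarz inequality shows that the largest component of $Q$ has size $o_P(n)$.

Fix $\delta>0$. There are constants $C$ and $\epsilon$, with $C\epsilon^\delta\le1/2$, such that for $N\le\epsilon n$ the expected number of $N$-sets spanning at least $(1+\delta)N$ edges is at most
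\begin{align*}
  (en/N)^N(eNp/2)^{(1+\delta)N}\le\{C(N/n)^\delta\}^N.
\end{align*}
The sum over $N\le\epsilon n$ tends to zero. Hence, with high probability, each component of $Q$ with $N$ vertices has $N'\le(1+\delta)N$ edges.

Consider a component $Q_0$ that contains an $r$-branch point. Obtain $Q_{j+1}$ from $Q_j$ by deleting all vertices of degree one. For $j<r$, the graph $Q_j$ is connected and retains the first $r-j$ edges of the three paths from every $r$-branch point of $Q_0$. Each round deletes equally many vertices and edges, so
\begin{align*}
  \sum_{v\in Q_j}\{\deg_{Q_j}(v)-2\}=2(N'-N)\le2\delta N.
\end{align*}
Each $r$-branch point contributes at least $1$ to this sum, and the only negative terms are a $-1$ for each leaf. The sets of leaves of $Q_0,\dots,Q_{r-1}$ are disjoint, so one of them has size at most $N/r$. Thus $Q_0$ has at most $(2\delta+1/r)N$ branch points. Sum over the components, use exchangeability, and let $\delta\to0$.
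\end{proof}

\section{Analyzing the Fixed-Point Equation} \label{as:gf}

We call a finite rooted tree \emph{admissible} if applying \eqref{eqn:recursion} from the leaves gives the state $\infty$ to no vertex other than the root. The non-root states are then real and non-zero.

A rooted tree is admissible with root state $\infty$ if and only if it is a block. In one direction, the rule $\psi_v=-g_v\psi_{v'}$, where $v'$ is the parent of $v$, defines a nowhere-zero eigenvector. In the other, induction from the leaves shows that $g_v=-\psi_v/\psi_{v'}$ for any nowhere-zero eigenvector $\psi$, and the equation at the root gives it the state $\infty$.

Give each isomorphism class $T$ of rooted trees the weight $s^{|T|}/|\Aut T|$, where $\Aut T$ is its group of root-preserving automorphisms. The rooted blocks have total weight $F(s)$. Let $B(s)$ be the total weight of the other admissible trees, and let $D=B+F$. An admissible tree is a root attached to any collection of trees counted by $B$, so
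\begin{align}
  D(s)=se^{B(s)}. \label{eqn:D}
\end{align}
Differentiating inside the radius of convergence gives $sD'=D(1+sB')$, and hence
\begin{align}
  sF'(s)=D(s)+sB'(s)\{D(s)-1\}. \label{eqn:identity}
\end{align}
Thus $sF'\le D$ where $D\le1$, and $sF'\ge D$ where $D\ge1$. At the radius of convergence, $F'$ denotes the sum of the differentiated series.

\begin{lemma} \label{lem:gf}
Let $u$ solve \eqref{eqn:fixed}, and let $s=ce^{-u}$.
\begin{enumerate}
\item[(a)] If $D(s)\le u$ and $usF'(s)\le1$, then $D(s)\le1$.
\item[(b)] If $D(s)\le1$, then $D(s)e^{-D(s)}=ue^{-u}$, and $\bar u\bar sF'(\bar s)<1$ whenever $\bar u>u$ and $0\le\bar s\le ce^{-\bar u}$. In particular, $u$ is the largest solution of \eqref{eqn:fixed}.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), suppose that $D(s)>1$, so that $u>1$. For $\bar s$ slightly below $s$ we have $D(\bar s)>1$. By \eqref{eqn:identity}, $sF'(s)\ge\bar sF'(\bar s)>1$, which is a contradiction.

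For (b), write $D=D(s)$. By \eqref{eqn:D} and \eqref{eqn:fixed}, $De^{-D}=se^{-F(s)}=ue^{-u}$. The ratio $D(\bar s)/\bar s$ is non-decreasing in $\bar s$, so \eqref{eqn:identity} gives
\begin{align}
  \bar u\bar sF'(\bar s)\le\bar uD(\bar s)\le De^u\,\bar ue^{-\bar u}. \label{eqn:bound}
\end{align}
If $u<1$, then $D=u$, and the right side is at most $ue^{u-1}<1$. If $u\ge1$, the right side is less than $Du$. In that case the inequality $2\log u\le u-1/u$ gives $De^{-D}=ue^{-u}\le u^{-1}e^{-1/u}$, and so $D\le1/u$. In both cases the left side of \eqref{eqn:bound} is less than one. It follows that $\log(\bar u/c)+F(ce^{-\bar u})$ is strictly increasing for $\bar u\ge u$, so \eqref{eqn:fixed} has no larger solution.
\end{proof}

\section{Proof of Proposition \ref{prop:influence}} \label{as:prop}

For $x\in[0,1]$, write $u(x)=ce^{-cx}$ and $s(x)=ce^{-u(x)}$. Then $u(x)$ solves \eqref{eqn:fixed} if and only if $cx=F\{s(x)\}$.

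\subsection{The Distribution of Clusters}

We first work under $\PP_{R,\nu}$, and write $x_i=x_i(\nu)$. The \emph{height} $h(v)$ of a vertex is $R$ minus its depth. If a vertex has a state other than $0$ and $*$, its \emph{cluster} consists of itself and the descendants that it reaches through vertices of non-zero state. A cluster that avoids the boundary is admissible, and it is a block exactly when its root has state $\infty$.

A vertex of height $h\ge1$ has state $0$ exactly when it has a child of state $\infty$. This has probability $1-e^{-cx_{h-1}}$. A vertex of height $h\ge2$ therefore has a Poisson number of children of non-zero state, with mean $u(x_{h-2})$.

Let $T$ be admissible, and suppose that its root has $n_i$ subtrees of type $T_i$. The root of our tree has cluster $T$ when exactly $n_i$ children have cluster $T_i$ and no other child has non-zero state. If a child has cluster $T_i$ with probability $p_i$, this event has probability $e^{-u(x_{R-2})}\prod_i(cp_i)^{n_i}/n_i!$. By induction,
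\begin{align}
  c\,\PP_{R,\nu}(\text{the root has cluster }T)=\frac{1}{|\Aut T|}\prod_{v\in T}s(x_{h(v)-2}), \label{eqn:cluster}
\end{align}
provided that all heights in $T$ are at least two.

Let $z_R$ be the value of $x_R(\nu)$ when $\nu$ is the point mass at $*$. The subspace \eqref{eqn:subspace} is monotone under inclusion, and $L(*)$ is the smallest subspace. Thus, if the root has a state other than $*$ under this boundary condition, it has the same state under every boundary condition. In particular, $z_R\le x_R(\nu)$ for all $\nu$, and $z_R$ increases to a limit $z$.

With the boundary state $*$, the cluster of the root avoids the boundary. Formula \eqref{eqn:cluster} then also holds for clusters with vertices of height one, if we set $z_{-1}=0$. Summing over blocks and using monotone convergence gives
\begin{align}
  cz=F\{s(z)\}. \label{eqn:wired}
\end{align}

Now let $X$ be the limit in distribution of $\nu_n(\infty)$ along a subsequence. By Lemma \ref{lem:tree}(c), $(x_0(\nu_n),\dots,x_R(\nu_n))$ converges along it to $(X,\dots,X)$ for every $R$. Sum \eqref{eqn:cluster} over any finite set of admissible trees, with $R$ large. The sum is at most $c$ times the probability of a non-zero state, which is $u(x_{R-1})$. If the trees are blocks, it is at most $cx_R$. Passing to the limit shows that, almost surely,
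\begin{align}
  X\ge z,\qquad D\{s(X)\}\le u(X),\qquad F\{s(X)\}\le cX. \label{eqn:constraints}
\end{align}

\subsection{Excluding Supercritical Solutions}

Let $F_{<j}$ be the sum of the terms of $F$ with degree less than $j$, and set $\rho_j(x)=x-F_{<j}\{s(x)\}/c$. By \eqref{eqn:constraints}, $\rho_j(X)$ is non-negative and non-increasing in $j$. We claim that for every $J$,
\begin{align}
  c\,u(X)\sum_{j=1}^J\rho_j(X)\le1\quad\text{almost surely}. \label{eqn:stable}
\end{align}

Fix $J$, and define the following notions recursively on a labeled tree.
\begin{itemize}
\item Every vertex of state $\infty$ is \emph{$0$-deep}.
\item An \emph{$r$-link} of $v$ is a child $b$ of $v$ such that $b$ has exactly one child of state $\infty$, and that child is $r$-deep. Note that $b$ has state $0$.
\item A vertex of state $\infty$ is \emph{$(r+1)$-deep} if one of the first $J$ vertices of its cluster, in breadth-first order, has an $r$-link.
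\end{itemize}
Let $\mathcal B_r$ be the event that the root has state $\infty$ and has at least three $r$-links.

We compute the probability of $\mathcal B_r$ under $\PP_{R,\nu}$, with $R$ fixed and large in terms of $J$ and $r$. Write $x=x_0$. Below, $\approx$ denotes equality up to an error that tends to zero, uniformly in $\nu$, as $\max_{i\le R}|x_i-x|\to0$.

Children of state $0$ do not affect \eqref{eqn:recursion}, and by Poisson splitting they are independent of the other children. Applying this at each vertex of a cluster shows that, given the cluster and its states, the numbers of $r$-links of its vertices are independent Poisson variables. Suppose that vertices at the relevant heights are $r$-deep with probability $\approx q$. Then the means of these Poisson variables are $\approx c\cdot cqe^{-cx}=cu(x)q$. Also, by \eqref{eqn:cluster}, a vertex has state $\infty$ and a cluster of size at least $j$ with probability $\approx\rho_j(x)$.

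By induction on $r$, a vertex of sufficient height is therefore $r$-deep with probability $\approx q_r(x)$, where $q_0(x)=x$, $q_{r+1}(x)=f_x\{q_r(x)\}$, and
\begin{align*}
  f_x(q)=\sum_{j=1}^{J-1}\{\rho_j(x)-\rho_{j+1}(x)\}\big(1-e^{-jcu(x)q}\big)+\rho_J(x)\big(1-e^{-Jcu(x)q}\big).
\end{align*}
With $\pi(t)=1-e^{-t}(1+t+t^2/2)$, we obtain
\begin{align}
  \PP_{R,\nu}(\mathcal B_r)\approx x\,\pi\{cu(x)q_r(x)\}. \label{eqn:three}
\end{align}
The right side is continuous in $x$.

Next, we interpret $\mathcal B_r$ for the labeled neighborhood of vertex $1$, using Lemma \ref{lem:tree}(a). The root lies in $\supp K$ because its state is $\infty$. Suppose that a vertex $v$ of the tree lies in $\supp K$, and let $\psi\in K$.
\begin{itemize}
\item If a child $w$ of $v$ has a real non-zero label $g$, then $\psi_w=-g\psi_v$. Thus $w$ is parallel to $v$, and $vw$ is an edge of $Q$.
\item If $b$ is a link of $v$, and $w$ is its child labeled $\infty$, then $\psi_b=0$. The other children of $b$ have labels other than $\infty$, so $\psi$ vanishes on them too. The equation at $b$ reads $\psi_v+\psi_w=0$. Thus $w$ is parallel to $v$, and $vb$ and $bw$ are edges of $Q$.
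\end{itemize}
On $\mathcal B_r$, vertex $1$ therefore starts three downward paths in $Q$ of length at least $r$, so it is an $r$-branch point. Combining \eqref{eqn:three} with Lemmas \ref{lem:tree} and \ref{lem:branch} gives
\begin{align}
  \E\big[X\,\pi\{cu(X)q_r(X)\}\big]\le1/r\quad\text{for every }r. \label{eqn:small}
\end{align}

The function $f_X$ is non-decreasing, $f_X(0)=0$, and $f_X'(0)$ is the left side of \eqref{eqn:stable}. If $f_X'(0)>1$, then $X>0$ and there is $\bar q\in(0,X]$ with $f_X(\bar q)\ge\bar q$. This implies $q_r(X)\ge\bar q$ for all $r$. By \eqref{eqn:small} and Fatou's lemma, this has probability zero, which proves \eqref{eqn:stable}.

\subsection{Identifying the Limit}

Let $J\to\infty$ in \eqref{eqn:stable}. The series converges, so $\rho_j(X)\to0$. This means that $cX=F\{s(X)\}$, so $u(X)$ solves \eqref{eqn:fixed}. Since $\sum_{j\ge1}\{F(s)-F_{<j}(s)\}=sF'(s)$, we also have $u(X)s(X)F'\{s(X)\}\le1$.

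By \eqref{eqn:constraints} and Lemma \ref{lem:gf}, $D\{s(X)\}\le1$ and $u(X)$ is the largest solution of \eqref{eqn:fixed}. But $u(z)$ is also a solution by \eqref{eqn:wired}, and $u(z)\ge u(X)$. Hence, almost surely,
\begin{align}
  X=z=x_*,\qquad F(s_*)\le D(s_*)\le1. \label{eqn:limit}
\end{align}
The subsequence was arbitrary, so $\nu_n(\infty)\to x_*$ in probability. By \eqref{eqn:support}, $|\supp K|/n\to x_*$ in probability.

It follows that $\PP(g_1=\infty)\to x_*$. Lemma \ref{lem:tree} with $R=1$ gives $\PP(g_1=0)\to1-e^{-cx_*}$. By \eqref{eqn:influence}, these are the limits of $\PP(\Delta_1=1)$ and $\PP(\Delta_1=-1)$.

Finally, Lemma \ref{lem:tree}(a) and the monotonicity noted above show that, with high probability, $\Delta_1=\Delta_1^R$ whenever $\Delta_1^R\neq0$. Therefore,
\begin{align*}
  \limsup_n\PP(\Delta_1\ne\Delta_1^R)\le(x_*-z_R)+\big(e^{-cz_{R-1}}-e^{-cx_*}\big),
\end{align*}
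which tends to zero as $R\to\infty$. \qed

\section{Proof of Theorem \ref{thm:mass}} \label{as:mass}

The first claim is contained in \eqref{eqn:limit}. We next study how $u_*$ depends on $c$. The set $\{s\ge0:D(s)\le1\}$ is a compact interval $[0,s_0]$, on which $D$, $F$ and $\Theta'$ are continuous. By Lemma \ref{lem:gf}(b) and \eqref{eqn:limit}, $u_*(c)$ is the only solution of \eqref{eqn:fixed} with $ce^{-u}\le s_0$, and it lies in $[c/e,c]$. Uniqueness and compactness show that $u_*(c)$ is continuous.

The map $c\mapsto u_*(c)$ is also injective. Indeed, $u_*$ determines $D(s_*)$ by Lemma \ref{lem:gf}(b), hence $s_*$, and hence $c=s_*e^{u_*}$. Thus $u_*(c)$ is monotone.

For $\gamma\in[0,1]$, write $s=(1-\gamma)ce^{-u}$ and define
\begin{align*}
  \Psi(c,\gamma,u)=\Theta(s)-c+u+u\log(c/u).
\end{align*}
We only evaluate $\Psi$ where $s\le s_0$. Replacing $\Theta$ by its tangent line beyond $s_0$ makes $\Psi$ continuously differentiable. For $s\le s_0$ and $\gamma<1$,
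\begin{align}
  \frac{\partial\Psi}{\partial u}=\log(c/u)-F(s),\qquad \frac{\partial\Psi}{\partial c}=\frac{F(s)+u}{c}-1,\qquad \frac{\partial\Psi}{\partial\gamma}=-\frac{F(s)}{1-\gamma}. \label{eqn:partials}
\end{align}
The first derivative vanishes along the continuous monotone path $t\mapsto(t,0,u_*(t))$, and $\Psi\to0$ along this path as $t\to0$. The chain rule for Stieltjes integrals gives
\begin{align}
  \int_0^c\frac{\partial\Psi}{\partial c}(t,0,u_*(t))\,dt=\Psi(c,0,u_*(c))=c\,m_c(\lambda). \label{eqn:envelope}
\end{align}

Now take $p=c/n$, $\theta=n^{-3/4}$ and $\theta'=n^{-7/8}$. Let $G_{n,k}$ be the subgraph induced on $\{1,\dots,k\}$. Then
\begin{align*}
  \E\dim K(G_n)=\sum_{k=1}^n\E\{\dim K(G_{n,k})-\dim K(G_{n,k-1})\},
\end{align*}
and each term lies in $[-1,1]$. If $k/n\to\tau\in(0,1]$, Proposition \ref{prop:influence} applies to $G_{n,k}$ with mean degree $t=\tau c$. The $k$th term then converges to $x_*(t)-1+e^{-tx_*(t)}$, which is the integrand in \eqref{eqn:envelope}. Dominated convergence and \eqref{eqn:close} give $\E M_n(\lambda)/n\to m_c(\lambda)$.

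Changing the edges at one vertex changes $M_n(\lambda)$ by at most two. Revealing the vertices one at a time therefore gives $\Var M_n(\lambda)\le4n$, and convergence in probability follows. \qed

\section{Proof of Theorem \ref{thm:local}} \label{as:local}

\subsection{The Span of Local Eigenvectors}

Give the vertices independent $\text{Unif}(0,1)$ priorities. We call $v$ a \emph{leader} if some $\lambda$-eigenvector is supported within distance $R$ of $v$, is non-zero at $v$, and vanishes at all vertices of smaller priority. These eigenvectors form a triangular system, so $M_n^R(\lambda)$ is at least the number of leaders.

Suppose that $v$ has priority $\gamma$. Each other vertex is then required to have value zero, independently with probability $\gamma$. At such a vertex we intersect \eqref{eqn:subspace} with $\{t=0\}$. This keeps the state $0$ and turns every other state into $*$.

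Run this modified recursion on the Galton--Watson tree of depth $R$, with boundary state $*$, and let the root also be constrained with probability $\gamma$. Let $z_R(\gamma)$ be the probability that the root has state $\infty$. Then
\begin{align}
  \liminf_n\frac{\E M_n^R(\lambda)}{n}\ge\int_0^1\frac{z_R(\gamma)}{1-\gamma}\,d\gamma. \label{eqn:leaders}
\end{align}

By monotonicity of the subspaces, $z_R(\gamma)$ increases to a limit $z(\gamma)\le x_*$, which is non-increasing in $\gamma$. Every vertex of a cluster must be unconstrained, so each factor in \eqref{eqn:cluster} is multiplied by $1-\gamma$. As in \eqref{eqn:wired}, we obtain $cz(\gamma)=F[(1-\gamma)s\{z(\gamma)\}]$. Thus $u_\gamma=ce^{-cz(\gamma)}$ is a zero of $\partial\Psi/\partial u\,(c,\gamma,\cdot)$ in $[u_*,c]$.

By Lemma \ref{lem:gf}(b), this function is strictly decreasing on $[u_*,c]$, so the zero is unique. Hence $u_\gamma$ is continuous and monotone in $\gamma$, with $u_0=u_*$ and $u_1=c$. Using \eqref{eqn:partials} as before,
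\begin{align*}
  \int_0^1\frac{cz(\gamma)}{1-\gamma}\,d\gamma=\Psi(c,0,u_*)-\Psi(c,1,c)=c\,m_c(\lambda).
\end{align*}
The right side of \eqref{eqn:leaders} therefore increases to $m_c(\lambda)$. Since $\E M_n(\lambda)/n\to m_c(\lambda)$, part (i) follows.

\subsection{The Support of the Eigenspace}

By symmetry, we may replace $\{1,\dots,k_n\}$ by a uniform set $W$ of size $k_n$ that is independent of the graph. Take $\theta=k_n/(2n)$ and $\theta'=\theta/\sqrt{k_n}$, which satisfy \eqref{eqn:rates}. With high probability $|U|\le k_n$, so we can couple $W$ to contain $U$ with high probability. Then $S_n\subseteq\supp K$, and Proposition \ref{prop:influence} gives $|S_n|/n\le x_*+o_P(1)$.

Conversely, $v\in S_n\cap S_n^R$ whenever $\Delta_v^R=1$ and the depth-$R$ neighborhood of $v$ avoids $W$. Thus $\liminf_n\E|S_n\cap S_n^R|/n\ge z_R$. Since $z_R\to x_*$, both claims of part (ii) follow. \qed

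\section{Proof of Theorem \ref{thm:clt}} \label{as:clt}

\subsection{The Remainder Term}

Take $\theta=n^{-3/4}$ and $\theta'=n^{-7/8}$, and use the same marks for every $\lambda_j$. Fix $b\in\R^d$ and let $M=\sum_jb_jM_n(\lambda_j)$. Let $\widetilde M$, $\Delta_k$ and $\Delta_k^R$ denote the same linear combinations of the perturbed dimensions, the influences, and their local approximations.

Let $\E_k$ denote expectation given $\alpha$, $\beta$ and the marked subgraph on $\{1,\dots,k\}$. The value of $\widetilde M$ on $G_n-k$ has the same expectation under $\E_k$ and $\E_{k-1}$. Therefore,
\begin{align*}
  \widetilde M-\E_0\widetilde M=\sum_{k=1}^n(\E_k-\E_{k-1})\Delta_k.
\end{align*}
Define $\xi_k=(\E_k-\E_{k-1})\Delta_k^R$ and $Z_n^R=n^{-1/2}\sum_k\xi_k$. By \eqref{eqn:close}, $M-\E M$ and $\widetilde M-\E_0\widetilde M$ differ by $O(n^{1/4})$ in $L_2$. Since martingale differences are orthogonal,
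\begin{align}
  \limsup_n\E\left(\frac{M-\E M}{\sqrt n}-Z_n^R\right)^2\le\limsup_n\E(\Delta_1-\Delta_1^R)^2. \label{eqn:remainder}
\end{align}
By Proposition \ref{prop:influence}, the right side tends to zero as $R\to\infty$.

\subsection{Normality of the Leading Term}

We use the following form of the martingale central limit theorem \citep[Theorem 3.2]{hh}. If an array of martingale differences $\xi_k$ is uniformly bounded and $n^{-1}\sum_k\xi_k^2$ converges in probability to a constant $\sigma^2$, then $n^{-1/2}\sum_k\xi_k\to N(0,\sigma^2)$.

Let $G^{(k)}$ be obtained from $G_n$ by resampling every pair that is not contained in $\{1,\dots,k\}$. Because $\Delta_k^R$ does not depend on the marks,
\begin{align*}
  \xi_k=\E\big\{\Delta_k^R(G^{(k)})-\Delta_k^R(G^{(k-1)})\mid G_n\big\}.
\end{align*}
Let $Y_k$ be the product of two conditionally independent copies of the difference inside this expectation, with fresh resampling for each $k$. Then $\xi_k^2=\E(Y_k\mid G_n)$, and $\Cov(\xi_k^2,\xi_l^2)=\Cov(Y_k,Y_l)$ for $k\ne l$.

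Form the union of the eight graphs that appear in $Y_k$ and $Y_l$, and color each edge by the set of graphs that contain it. Different pairs are independent, and each is present with probability at most $8c/n$. The variables $Y_k$ and $Y_l$ are bounded functions of the colored depth-$R$ neighborhoods of $k$ and $l$. These neighborhoods can be coupled with independent copies unless they meet, which has probability $O(1/n)$. Hence $\Cov(\xi_k^2,\xi_l^2)=O(1/n)$ uniformly in $k\ne l$.

When $k/n\to\tau\in(0,1)$, the colored neighborhood that determines $Y_k$ converges to a Poisson Galton--Watson tree with two types, corresponding to vertices below and above $k$. Thus $\E\xi_k^2=\E Y_k$ has a limit that depends only on $\tau$. By dominated convergence and Chebyshev's inequality, $n^{-1}\sum_k\xi_k^2$ converges in mean and in probability to a constant $\sigma_R^2$. Therefore $Z_n^R\to N(0,\sigma_R^2)$ and $\Var Z_n^R\to\sigma_R^2$.

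By \eqref{eqn:remainder}, $\sigma_R$ is a Cauchy sequence. Its limit $\sigma$ satisfies $n^{-1}\Var M\to\sigma^2$ and $n^{-1/2}(M-\E M)\to N(0,\sigma^2)$. Since $b$ was arbitrary, polarization gives the existence of $\Sigma$, and the Cram\'er--Wold theorem gives joint convergence.

\subsection{Positivity of the Variance}

If $\lambda$ is not a totally real algebraic integer, then $M_n(\lambda)=0$. Otherwise, let $T$ be a block, with $t$ vertices. We now work with a single $\lambda$ and no marks, so that $\Var M_n(\lambda)=\sum_k\E\{(\E_k-\E_{k-1})\Delta_k\}^2$.

If the component of $k$ is a copy of $T$, then $g_k=\infty$ and $\Delta_k=1$. If it is a copy of $T$ with $k$ attached as an additional leaf, then $g_k=0$ and $\Delta_k=-1$.

Let $\epsilon=\min[1/2,\,1/\{4c(t+1)\}]$ and consider $k>(1-\epsilon)n$. With high probability, uniformly in such $k$, the graph $G_{n,k-1}$ has order $n$ components isomorphic to each tree with at most $t$ vertices. Given such a graph, the component of $k$ in $G_{n,k}$ takes each of the two forms above with probability at least some constant $\kappa>0$.

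In either case, that component gains no further edge in $G_n$ with probability at least $1-(t+1)c\epsilon\ge3/4$. Hence $\E_k\Delta_k\ge1/2$ in the first case and $\E_k\Delta_k\le-1/2$ in the second. The conditional variance of $\E_k\Delta_k$ given $G_{n,k-1}$ is therefore at least $\kappa/4$. Summing over $k$ gives $\liminf_nn^{-1}\Var M_n(\lambda)\ge\epsilon\kappa/4>0$. \qed

\end{document}
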